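\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsfonts, amssymb, amsmath, amsthm, hyperref}
\allowdisplaybreaks

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sw}{\mathcal{S}}
\newcommand{\Gl}{\mathcal{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Exponentially decaying Navier-Stokes flows]{Solution to the exponential decay problem for Navier-Stokes flows in $\R^3$ with Schwartz data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
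We show that the Navier-Stokes equations in $\R^3$ have non-zero solutions with initial velocity in the Schwartz space and exponentially decaying energy. Such initial velocities are dense, in every Sobolev norm, among all Schwartz data with a global smooth solution. The proof rests on the solution of a nonlinear unrestricted moment problem. It also yields flows that return to the Schwartz space at finitely many prescribed times.
\end{abstract}

\maketitle

\section{Introduction}
In 1934, Leray \cite{Leray} asked whether the energy of a solution of the Navier-Stokes equations
\begin{equation}\label{NS}
\partial_t u - \Delta u + u\cdot\nabla u + \nabla p = 0, \qquad \dv u = 0, \qquad u(0) = u_0,
\end{equation}
in $\R^3$ tends to zero as $t \to \infty$. By the work of Schonbek \cite{S85} and Wiegner \cite{Wiegner}, one has $\|u(t)\|_{L^2} = O(t^{-5/4})$ if $u_0$ is rapidly decreasing. For the heat equation, the decay is exponential as soon as $\widehat{u}_0$ vanishes near the origin. Schonbek \cite{S91} showed in 1991 that the nonlinear term destroys this in general. She also pointed out that planar flows with radial vorticity, which solve the heat equation, can decay exponentially. These examples have analogues in all even dimensions \cite{SSS}, but the construction fails in odd dimensions. To the best of our knowledge, it has remained open whether a non-zero rapidly decreasing initial velocity in $\R^3$ can lead to exponential decay, or even to decay faster than every power of $t$; see \cite{MS, B04} for background. In this article, we answer both questions affirmatively.

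To describe what is known, we write $\Sw_\sigma$ for the space of real divergence-free Schwartz vector fields on $\R^3$, and $\Gl$ for the set of all $u_0 \in \Sw_\sigma$ for which \eqref{NS} has a global smooth solution; see Section \ref{sect-prel}. The set $\Gl$ contains all $u_0 \in \Sw_\sigma$ that are small in $H^1$. Miyakawa and Schonbek identified the first obstruction to fast decay. For data in $\Gl$, their result reads as follows.

\begin{theorem}\label{prev}\cite{MS}
Let $u_0 \in \Gl$. Then, $\|u(t)\|_{L^2} = o(t^{-5/4})$ if and only if the first order moments of $u_0$ vanish and the matrix $\int_0^\infty\!\int_{\R^3} u \otimes u \dd x \dd t$ is a multiple of the identity.
\end{theorem}

\noindent The second condition involves the whole solution, and faster rates require further conditions of this kind. Brandolese \cite{B04} satisfied finitely many of them by imposing polyhedral symmetry. This method ends with the icosahedral group and the rate $t^{-13/4}$. Gallay and Wayne \cite{GW} described the small solutions with $\|u(t)\|_{L^2} = o(t^{-5/4})$ as an invariant manifold in a space of localized vorticities; the corresponding velocities need not be rapidly decreasing. Brandolese and Okabe \cite{BO} obtained the rate $o(t^{-5/4})$ without symmetry by adding an external force. Our main result uses neither symmetry nor forcing.

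\begin{theorem}\label{main} The following statements hold.
\begin{itemize}
\item[$(a)$] Let $\kappa > 0$ and let $\T \subset [0,\infty)$ be finite. There is $u_0 \in \Gl \setminus \{0\}$ whose solution satisfies
$$
\|u(t)\|_{L^2} = O(e^{-\kappa t}) \qquad \mbox{and} \qquad u(\tau) \in \Sw_\sigma \mbox{ for all } \tau \in \T.
$$
\item[$(b)$] Let $U_0 \in \Gl$, $N \in \N$ and $\varepsilon > 0$. There is $u_0 \in \Gl$ with $\|u_0 - U_0\|_{H^N} \leq \varepsilon$ whose solution satisfies $\|u(t)\|_{L^2} = O(e^{-\kappa t})$ for some $\kappa > 0$.
\end{itemize}
\end{theorem}

\noindent No smallness of $U_0$ is assumed in $(b)$. The second property in $(a)$ should be compared with the instantaneous spreading of the velocity \cite{DS, BM}: At positive times, a generic solution decays only like $|x|^{-4}$. Brandolese \cite{B09} constructed flows that decay like $|x|^{-5}$ at times close to finitely many given ones.

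Our approach has a parallel in Debrouwere's solution of the Stieltjes moment problem in Gelfand-Shilov spaces \cite{Deb}. In that problem, two infinite families of conditions have to be met, namely, prescribed moments and flatness at a point. Debrouwere meets the first family with functions having compactly supported Fourier transform. He then shows that the second family can be met inside the space of functions with vanishing moments, so that the first is not disturbed \cite[Sect.\ 4--6]{Deb}. We face two such families as well. Exponential decay prescribes the low frequencies of $u_0$, and we achieve it by a correction with compactly supported Fourier transform. The resulting $u_0$ is rapidly decreasing if all harmonic moments of the nonlinear term vanish. We solve this second, nonlinear, moment problem by varying only fields whose Fourier transform vanishes near the origin.

Our ingredients have classical sources. The low frequency correction is a form of the Lyapunov-Perron method; invariant manifolds were brought to this subject in \cite{GW}. The link between harmonic moments and spatial decay goes back to \cite{DS, BM, B04}. Adjusting high moments by small, remote corrections is familiar from the linear unrestricted moment problem \cite{Boas, Polya}. Producing a given stress by plane waves is borrowed from convex integration \cite{DLS}.

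The article is organized in the following way. Section \ref{sect-prel} contains notation and known facts. In Section \ref{sect-spaces}, we introduce an integral equation for exponentially decaying flows and the associated moment mapping. The auxiliary Sections \ref{sect-tools} and \ref{sect-packets} provide two fixed point lemmas and treat the quadratic part of the moment problem. We prove Theorem \ref{main} in Section \ref{sect-main}. In Section \ref{sect-compact}, we show that the data in Theorem \ref{main}$(a)$ cannot have compact support.

\section{Preliminaries}\label{sect-prel}
\subsection{Notation}
We write $\N = \{0,1,2,\ldots\}$, $\langle x \rangle = (1+|x|^2)^{1/2}$ and $\|\cdot\|_q = \|\cdot\|_{L^q(\R^3)}$. Vector fields are real, and $\Sw$ denotes the Schwartz space of functions or fields on $\R^3$. The Fourier transform is $\widehat{f}(\xi) = \int f(x) e^{-ix\cdot\xi} \dd x$. The Leray projection $\PP$ is the Fourier multiplier with symbol $\PP(\xi) = I - \xi\otimes\xi/|\xi|^2$. The space of real homogeneous harmonic polynomials of degree $k$ is denoted by $\mathcal{H}_k$.

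For divergence-free fields $v$ and $w$ we set $v \odot w = \frac12(v\otimes w + w \otimes v)$ and
\begin{equation}\label{lamb}
\ell(v,w) := \tfrac12 (v \times \curl w + w \times \curl v) = \tfrac12\nabla(v\cdot w) - \dv (v \odot w).
\end{equation}
Thus, \eqref{NS} may be written as $\partial_t u - \Delta u = \PP \ell(u,u)$. This equation is invariant under the scaling $u \mapsto u^\lambda$, where $u^\lambda(t,x) = \lambda u(\lambda^2 t, \lambda x)$.

\subsection{Smooth solutions}
A \emph{global smooth solution} is a solution that belongs to $C([0,\infty);H^N)$ for all $N \in \N$. A \emph{mild solution} is a solution of
$$
u(t) = e^{t\Delta}u_0 - \int_0^t e^{(t-s)\Delta}\PP \dv (u\otimes u)(s) \dd s.
$$
We will use the following known results.

\begin{theorem}\label{known} The following statements hold.
\begin{itemize}
\item[$(a)$] \emph{(\cite{Leray}, \cite[Sect.\ 4]{KNSS})} Let $u$ be a bounded mild solution on $[0,\infty)$ with $u_0 \in H^N$ for all $N \in \N$. Then, $u$ is a global smooth solution. For each $k \in \N$ there are $C,\delta > 0$ such that $\|\nabla^k u(t+\delta)\|_\infty \leq C\|u(t)\|_\infty$ for all $t \geq 0$.
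\item[$(b)$] \emph{(\cite{Wiegner, SW})} Let $u_0 \in \Gl$. Then, $\|\nabla^k u(t)\|_2 \leq C_k(1+t)^{-3/4-k/2}$ for all $k \in \N$. Hence, by interpolation, $\|\nabla^k u(t)\|_\infty \leq C_k(1+t)^{-(3+k)/2}$.
\end{itemize}
\end{theorem}

\subsection{Harmonic moments}
The operator $\PP$ does not preserve $\Sw$. The obstruction consists of the moments in the next lemma.

\begin{lemma}\label{harmonic}
Let $F \in \Sw$ be a vector field with $\int F\cdot\nabla H \dd x = 0$ for all harmonic polynomials $H$. Then, $\PP F \in \Sw$.
\end{lemma}
\begin{proof}
Set $f = \dv F$ and let $P_k$ be the homogeneous part of degree $k$ of the Taylor series of $\widehat f$ at $0$. The assumption means that $H(\partial)P_k = 0$ for all $H \in \mathcal{H}_k$. For the inner product $P(\partial)\overline{Q}$ on the homogeneous polynomials of degree $k$, the orthogonal complement of the harmonic ones consists of the multiples of $|\xi|^2$. Hence, $|\xi|^2$ divides each $P_k$. By Borel's theorem, there is $\psi \in C^\infty_c(\R^3)$ such that $\widehat f - |\xi|^2\psi$ is flat at $0$. Consequently, $\widehat f/|\xi|^2 \in \Sw$ and $\PP F = F - \nabla\Delta^{-1}f \in \Sw$.
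\end{proof}

\section{Spaces of exponentially decaying flows}\label{sect-spaces}
For $m \in \N$ and $R \geq 1$ we set $\rho_{m,R}(x) = (1+|x|/R)^m$. These weights are submultiplicative and satisfy
\begin{equation}\label{weights}
1 \leq \rho_{m,R} \leq 1 + R^{-1}\rho_{m,1}, \qquad \rho_{m,1} \leq R^m\rho_{m,R}.
\end{equation}
Let $E_m$ be the Banach space of all continuous divergence-free fields $v$ that vanish at infinity and satisfy $\rho_{m,1}\curl v \in L^1$. We use the equivalent norms
$$
|v|_{m,R} := \|v\|_\infty + \|\rho_{m,R}\curl v\|_1, \qquad R \geq 1.
$$
By mollification, \eqref{lamb} holds for $v,w \in E_m$. Moreover,
$$
[v,w]_{m,R} := \|v\odot w\|_\infty + \|\rho_{m,R}\,\ell(v,w)\|_1 \leq |v|_{m,R}\,|w|_{m,R}.
$$

Fix a real radial $\chi \in C^\infty_c(\R^3)$ with $\chi(\xi) = 1$ for $|\xi|^2 \leq 7$ and $\chi(\xi) = 0$ for $|\xi|^2 \geq 8$. We define
$$
G(t) := \begin{cases} e^{t\Delta}(1-\chi(D)), & t > 0,\\ -e^{t\Delta}\chi(D), & t \leq 0,\end{cases}
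\qquad
g(t) := \begin{cases} t^{-1/2}e^{-6t}, & t > 0,\\ e^{9|t|}, & t \leq 0.\end{cases}
$$
We identify $G(t)$ with its convolution kernel and write $K(t)$ for the kernel of $G(t)\PP\dv$.

\begin{lemma}\label{kernels}
For all $m \in \N$ and $t \in \R$ it holds that
$$
\|\rho_{m,1}\nabla G(t)\|_1 \leq C_m g(t), \qquad \|K(t)\|_1 + \| |x|^4K(t)\|_\infty \leq Cg(t).
$$
In addition, $\|\rho_{m,1}G(t)\|_1 \leq C_me^{-5t}$ for $t \geq -1$.
\end{lemma}
\begin{proof}
Inspection of the symbols shows that $G(t)/g(t)$ is bounded in $\Sw$ for $t \leq 0$ and for $t \geq 1$. For $0 < t < 1$, $G(t)$ differs from the heat kernel by a bounded family in $\Sw$. If $f$ runs through a bounded subset of $\Sw$, then $|\nabla^3\Delta^{-1}f(x)| \leq C\langle x\rangle^{-4}$. By scaling, the kernel of $e^{t\Delta}\PP\dv$ is therefore bounded by $C(t^{1/2}+|x|)^{-4}$. All the estimates follow.
\end{proof}

A \emph{gauge} is a continuous function $\phi$ on $[0,\infty)$ such that $e^{-5t} \leq \phi(t) \leq Ae^{-5t}$ for some $A \geq 1$. Given a gauge, let $X_m$ be the Banach space of all strongly measurable $v : [0,\infty) \to E_m$ for which the equivalent norms
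$$
\|v\|_{m,R} := \sup_{t \geq 0} \frac{|v(t)|_{m,R}}{\phi(t)}, \qquad R \geq 1,
$$
are finite. Then, $X := \bigcap_m X_m$ is a Fr\'echet space. For $v,w \in X_m$ we define
\begin{align*}
B(v,w)(t) &:= -\int_0^\infty K(t-s) * (v\odot w)(s) \dd s \\
&\phantom{:}= \int_0^\infty G(t-s)\PP\ell(v,w)(s) \dd s.
\end{align*}
The two expressions agree because their integrands are divergence-free, vanish at infinity and, by \eqref{lamb}, have the same curl. We estimate $B(v,w)$ by means of the first expression and its curl by means of the second. Lemma \ref{kernels} and \eqref{weights} give $\|\rho_{m,R}\nabla G(t)\|_1 \leq (C + C_m/R)g(t)$. Hence, there are a constant $C_*$, \emph{independent of $m$}, and numbers $R_m \geq 1$, with $R_0 = 1$, such that
\begin{equation}\label{B-pointwise}
|B(v,w)(t)|_{m,R} \leq C_*\int_0^\infty g(t-s)\,[v(s),w(s)]_{m,R} \dd s, \qquad R \geq R_m.
\end{equation}
We set
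\begin{gather*}
\beta := A^2C_*\sup_{t \geq 0}e^{5t}\int_0^\infty g(t-s)e^{-10s} \dd s < \infty,\\
\theta_{m,R}(v) := \sup_{t \geq 0}\frac{2C_*}{\phi(t)}\int_0^\infty g(t-s)\,|v(s)|_{m,R}\,\phi(s) \dd s.
\end{gather*}
Then, $\theta_{m,R}$ is a seminorm with $\theta_{m,R}(v) \leq 2\beta\|v\|_{m,R}$, and
\begin{equation}\label{B-norm}
2\|B(v,w)\|_{m,R} \leq \theta_{m,R}(v)\|w\|_{m,R}, \qquad R \geq R_m.
\end{equation}
By \eqref{weights}, every $v \in X_m$ satisfies
\begin{equation}\label{limits}
\|v\|_{m,R} \searrow \|v\|_{0,1}, \qquad \theta_{m,R}(v) \searrow \theta_{0,1}(v), \qquad \mbox{as } R \to \infty.
\end{equation}
Finally, the Fourier transform of $B(v,w)(0)$ is supported in $\{|\xi|^2 \leq 8\}$, and
\begin{equation}\label{B-zero}
\|B(v,w)(0)\|_{H^N} \leq C_N\int_0^\infty e^{8s}\|\ell(v,w)(s)\|_1 \dd s, \qquad N \in \N.
\end{equation}

Next, we introduce the closed subspace
$$
\D := \{ b \in \Sw_\sigma \,|\, \widehat b(\xi) = 0 \mbox{ for } |\xi|^2 \leq 7\}
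$$
of $\Sw_\sigma$. If $b$ runs through a bounded subset of $\D$, then $e^{5t}e^{t\Delta}b$, $t \geq 0$, is bounded in $\Sw$. We call $u \in X$ a \emph{flow with parameter $b \in \D$} if
\begin{equation}\label{flow}
u = e^{t\Delta}b + B(u,u).
\end{equation}
A flow is said to be \emph{admissible} (for the gauge $\phi$) if $\theta_{0,1}(u) < 1/2$.

Let $\T \subset [0,\infty)$ be a finite set containing $0$. For $k \geq 2$ let $Y_k$ be the finite-dimensional space of all real functions on $\T \times \mathcal{H}_k$ that are linear in the second variable. For $v,w \in X_k$ we define $\mu_k(v,w) \in Y_k$ by
$$
\mu_k(v,w)(\tau,H) := \int_\tau^\infty\!\!\int_{\R^3}\ell(v,w)\cdot\nabla H \dd x \dd t,
$$
and we write $\mu_k(v) = \mu_k(v,v)$. For $2 \leq k \leq n$ and $R \geq 1$ it holds that
\begin{equation}\label{mu-est}
|\mu_k(v,w)| \leq CR^{k-1}\int_0^\infty\|\rho_{n,R}\,\ell(v,w)\|_1 \dd t \leq CA^2R^{k-1}\|v\|_{n,R}\|w\|_{n,R}.
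\end{equation}
In particular, the \emph{moment mapping}
$$
\mathcal{M} : X \rightarrow \prod_{k \geq 2}Y_k : u \mapsto (\mu_k(u))_{k \geq 2}
$$
is continuous.

\begin{proposition}\label{flows}
Every flow $u$ is a global smooth solution of \eqref{NS} and satisfies
\begin{equation}\label{pointwise}
|u(t,x)| \leq Ce^{-5t}\langle x\rangle^{-2}.
\end{equation}
In particular, $\|u(t)\|_2 = O(e^{-5t})$. If $\mathcal{M}(u) = 0$, then $u(\tau) \in \Sw_\sigma$ for all $\tau \in \T$.
\end{proposition}
\begin{proof}
The definition of $G$ gives
$$
B(u,u)(t) = e^{t\Delta}\big[B(u,u)(0)\big] + \int_0^te^{(t-s)\Delta}\PP\ell(u,u)(s) \dd s.
$$
Hence, $u$ is a bounded mild solution with datum $u(0) = b + B(u,u)(0)$, which lies in every $H^N$ by \eqref{B-zero}. Theorem \ref{known}$(a)$ shows that $u$ is a global smooth solution and that $\|\nabla^ku(t)\|_\infty \leq C_ke^{-5t}$ for all $k \in \N$.

Set $\omega = \curl u$. On the unit ball centred at $x$, the field $e^{5t}\omega(t)$ is bounded in every $C^k$ and has $L^1$-norm $O(\langle x\rangle^{-m})$ for every $m$, uniformly in $t$. By the Gagliardo-Nirenberg inequality on this ball, $e^{5t}\omega(t)$, $t \geq 0$, is bounded in $\Sw$. The Biot-Savart law now yields \eqref{pointwise}.

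Since $\Delta u = -\curl\omega$, integrating the equation over $[\tau,\infty)$ gives
$$
u(\tau) = \curl\int_\tau^\infty\omega \dd t - \PP F, \qquad F = \int_\tau^\infty u\times\omega \dd t.
$$
Both integrals converge in $\Sw$, and $\int F \dd x = 0$ by \eqref{lamb}. If $\mathcal{M}(u) = 0$, Lemma \ref{harmonic} therefore applies to $F$, whence $u(\tau) \in \Sw_\sigma$.
\end{proof}

\section{Two fixed point tools}\label{sect-tools}
The first lemma allows us to perturb exact or approximate flows. A smallness condition for one weight suffices to control all weights.

\begin{lemma}\label{contraction}
Let $z,f \in X$, $m \in \N$ and $R \geq R_m$. Suppose that $\theta_{m,R}(z) < 1/2$ and $\|f\|_{m,R} < 1/(32\beta)$. Then, the equation
\begin{equation}\label{eta}
\eta = f + 2B(z,\eta) + B(\eta,\eta)
\end{equation}
has exactly one solution $\eta \in X_0$ with $\|\eta\|_{0,1} \leq 1/(8\beta)$. It belongs to $X$, satisfies $\|\eta\|_{m,R} \leq 4\|f\|_{m,R}$ and depends continuously on $f$ with respect to $\|\cdot\|_{m,R}$.
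\end{lemma}
\begin{proof}
Consider the closed ball of radius $1/(8\beta)$ in $(X_m,\|\cdot\|_{m,R})$. By \eqref{B-norm}, the right-hand side of \eqref{eta} has Lipschitz constant at most $3/4$ on this ball. As it sends $0$ to $f$, it maps the ball into itself. Its unique fixed point has norm at most $4\|f\|_{m,R}$ and is Lipschitz in $f$.

By \eqref{limits}, the hypotheses also hold for $(m,R) = (0,1)$ and, thus, for $(m',R')$ with $m'$ arbitrary and $R'$ large. All the resulting fixed points coincide by uniqueness in $X_0$. Hence, $\eta \in X$.
\end{proof}

Let $Y$ be a finite-dimensional real normed space. We say that $y_1,\ldots,y_J$ \emph{positively span} $Y$ if every vector in $Y$ is a combination of them with non-negative coefficients. This holds if and only if $\max_j\langle y',y_j\rangle > 0$ for all $y'$ in the unit sphere of the dual of $Y$. Hence, the property persists under small perturbations of the $y_j$.

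\begin{lemma}\label{brouwer}
Let $y_1,\ldots,y_J$ positively span $Y$ and let $c \in Y$. There are $\delta > 0$ and a compact set $S \subset (0,\infty)^J$ with the following property: Every continuous $\Phi : S \to Y$ with $|\Phi(s) - \sum_js_jy_j| \leq \delta$ on $S$ takes the value $c$.
\end{lemma}
\begin{proof}
Writing $c - \sum_jy_j$ as a non-negative combination, we find $s^0 \in [1,\infty)^J$ with $\sum_js^0_jy_j = c$. Let $T$ be a linear right inverse of $s \mapsto \sum_js_jy_j$. For small $\delta$, the set $S = \{s^0 + Ty \,|\, |y| \leq \delta\}$ is contained in $(0,\infty)^J$. The mapping $y \mapsto y + c - \Phi(s^0+Ty)$ sends the ball $\{|y| \leq \delta\}$ into itself. It has a fixed point by Brouwer's theorem.
\end{proof}

\section{The quadratic moment problem in $\D$}\label{sect-packets}
Fix $n \geq 2$ and set $Y^n := Y_2\times\cdots\times Y_n$. For $p \in \D$ and $x \in \R^3$ we define $y(p,x) \in Y^n$ by
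$$
y(p,x)(\tau,H) := \Big(\int_\tau^\infty\!\!\int_{\R^3}e^{t\Delta}p\otimes e^{t\Delta}p \dd x' \dd t\Big) : \nabla^2H(x),
$$
where $\tau \in \T$, $H \in \mathcal{H}_k$ and $2 \leq k \leq n$. All ordinary moments of a field in $\D$ vanish. We now show that these quadratic moments are nevertheless unrestricted, even if finitely many further linear conditions are imposed.

\begin{proposition}\label{packets}
There are points $x_1,\ldots,x_J \in \R^3\setminus\{0\}$ and infinite-dimensional subspaces $P_1,\ldots,P_J$ of $\D$ with the following properties:
\begin{itemize}
\item[$(1)$] There are pairwise disjoint compact sets $\Sigma_j = -\Sigma_j$ with $\operatorname{supp}\widehat p \subseteq \Sigma_j$ for all $p \in P_j$.
\item[$(2)$] For every choice of $p_j \in P_j\setminus\{0\}$, the vectors $y(p_j,x_j)$ positively span $Y^n$.
\end{itemize}
\end{proposition}
\begin{proof}
For $r > 3$ and $e,x \in \R^3\setminus\{0\}$ we define $q(r,e,x) \in Y^n$ by
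$$
q(r,e,x)(\tau,H) = \exp(-2\tau r^2)\,(e\otimes e) : \nabla^2H(x).
$$
A linear functional on $Y^n$ is given by a family $(H_\tau)_{\tau \in \T}$ in $\mathcal{H}_2\oplus\cdots\oplus\mathcal{H}_n$. Suppose that it is non-negative on all $q(r,e,x)$. Then, the matrix $\sum_\tau\exp(-2\tau r^2)\nabla^2H_\tau(x)$ is positive semidefinite for all $r > 3$ and $x \neq 0$. As its trace is zero, it vanishes. Varying $r$, we obtain $\nabla^2H_\tau = 0$ and, thus, $H_\tau = 0$ for all $\tau$.

The convex cone generated by the vectors $q(r,e,x)$ is therefore not contained in a half-space, so it equals $Y^n$. Hence, finitely many vectors $q_j = q(r_j,e_j,x_j)$ positively span $Y^n$. After a small perturbation, we may assume that the $r_j$ are distinct.

Choose $\xi_j \perp e_j$ with $|\xi_j| = r_j$, and let $\Sigma_j$ be the union of the closed balls of radius $\gamma > 0$ about $\pm\xi_j$. Let $P_j$ consist of all $p$ with $\widehat p(\xi) = \psi(\xi)\PP(\xi)e_j$, where $\psi$ is smooth, real, even and supported in $\Sigma_j$. For small $\gamma$, we have $P_j \subset \D$ and $(1)$ holds. Plancherel's theorem gives
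$$
y(p,x_j) = \frac{1}{(2\pi)^3}\int_{\Sigma_j}\frac{\psi(\xi)^2}{2|\xi|^2}\,q(|\xi|,\PP(\xi)e_j,x_j) \dd\xi.
$$
For $p \neq 0$, this is a positive multiple of a vector at distance $O(\gamma)$ from $q_j$, uniformly in $\psi$. Hence, $(2)$ holds for small $\gamma$.
\end{proof}

Given $p_j \in P_j$, $s \in (0,\infty)^J$ and $R \geq 1$, we set
\begin{equation}\label{h}
h := \sum_{j=1}^Js_j^{1/2}h_j, \qquad h_j(t,x) := (e^{t\Delta}p_j)(x - Rx_j).
\end{equation}
Notice that $h = e^{t\Delta}h(0)$ with $h(0) \in \D$.

\begin{lemma}\label{remote}
The following estimates hold as $R \to \infty$, uniformly for bounded $s$ and for $p_j$ in subsets of $P_j$ that are bounded in $\Sw$.
\begin{itemize}
\item[$(a)$] $\|h\|_{m,R} = O(1)$ and $\|\langle x\rangle^mh(0)\|_{H^N} = O(R^m)$ for all $m,N \in \N$.
\item[$(b)$] $(R^{2-k}\mu_k(h))_{2 \leq k \leq n} = \sum_js_j\,y(p_j,x_j) + O(R^{-1})$.
\item[$(c)$] Let $u$ be a fixed flow and let $w = h$ or $w = B(h,h)$. Then,
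$$
\|B(u,w)\|_{n,R} = O(R^{-2}), \qquad \mu_k(u,w) = O(R^{k-3}), \quad 2 \leq k \leq n.
$$
\end{itemize}
\end{lemma}
\begin{proof}
$(a)$ This holds because the fields $e^{5t}h_j(t,\cdot+Rx_j)$ form a bounded set in $\Sw$.

$(b)$ Let $H \in \mathcal{H}_k$. By \eqref{lamb} and $\Delta H = 0$,
$$
\int\ell(h_i,h_j)\cdot\nabla H \dd x = \int(h_i\odot h_j) : \nabla^2H \dd x.
$$
For $i \neq j$ this vanishes, as the Fourier transform of $h_i\odot h_j$ is supported in the compact set $\Sigma_i+\Sigma_j$, which does not contain $0$. For $i = j$ we translate and use
$$
\nabla^2H(x+Rx_j) = R^{k-2}\nabla^2H(x_j) + O(R^{k-3}\langle x\rangle^k).
$$

$(c)$ Set $d = \frac12\min_j|x_j|$ and $Q = \{|x| \leq dR\}$. We claim that
\begin{equation}\label{inside}
\|w(t)\|_{L^\infty(Q)} + \|\curl w(t)\|_{L^1(Q)} \leq CR^{-2}e^{-5t}.
\end{equation}
For $w = h$ this is clear. For $w = B(h,h)$, observe that $h\odot h$ and $\ell(h,h)$ are bounded by $C_me^{-10t}\sum_j\langle x-Rx_j\rangle^{-m}$ for every $m$. We split both into their parts inside and outside the ball $\{|x| \leq 3dR/2\}$.

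The inner parts are $O(R^{-2}e^{-10t})$ in $L^1\cap L^\infty$, and we apply the $L^1$-bounds for $K$ and $\nabla G$. The outer parts are $O(e^{-10t})$ in $L^1$ and are supported at distance at least $dR/2$ from $Q$. For these we use
$$
\sup_{|x| \geq dR/2}|K(t,x)| + \int_{|x| \geq dR/2}|\nabla G(t,x)| \dd x \leq CR^{-2}g(t),
$$
which follows from Lemma \ref{kernels}. This proves \eqref{inside}.

On the other hand, \eqref{pointwise} and $u \in X_{n+2}$ give
$$
\|u(t)\|_{L^\infty(\R^3\setminus Q)} + \|\rho_{n,R}\curl u(t)\|_{L^1(\R^3\setminus Q)} \leq CR^{-2}e^{-5t}.
$$
The norms $\|u\|_{n,R}$ and $\|w\|_{n,R}$ are bounded, and $\rho_{n,R} \leq (1+d)^n$ on $Q$. Hence, $[u(t),w(t)]_{n,R} \leq CR^{-2}e^{-10t}$. It remains to apply \eqref{B-pointwise} and \eqref{mu-est}.
\end{proof}

\section{The moment problem for Navier-Stokes flows}\label{sect-main}
We deduce Theorem \ref{main} from two propositions. The first one says that the moments of degree at least five can be prescribed without any restriction. The second one takes care of the remaining moments near an arbitrary global solution.

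\begin{proposition}\label{high}
Let $u$ be an admissible flow and let $c = (c_k)_{k \geq 2} \in \prod_{k \geq 2}Y_k$ be such that $c_k = \mu_k(u)$ for $k \leq 4$. For all $N \in \N$ and $\varepsilon > 0$ there is a flow $v \neq u$ with $\mathcal{M}(v) = c$ and $\|v(0)-u(0)\|_{H^N} \leq \varepsilon$.
\end{proposition}

\begin{proposition}\label{low}
Let $U$ be the solution with datum $U_0 \in \Gl$, let $N \in \N$ and let $\T = \{0\}$. There is $C > 0$ such that, for every large $\lambda$, there are a gauge and an admissible flow $u$ with $\mu_k(u) = 0$ for $2 \leq k \leq 4$ and $\|u(0)-U^\lambda(0)\|_{H^N} \leq C\lambda^{-3/4}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
$(a)$ We may assume that $0 \in \T$ and, by scaling, that $\kappa = 5$. Apply Proposition \ref{high} with $\phi(t) = e^{-5t}$, $u = 0$ and $c = 0$. By Proposition \ref{flows}, the resulting flow $v \neq 0$ has the required properties.

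$(b)$ Propositions \ref{low} and \ref{high} provide, for large $\lambda$, a flow $v$ with $\mathcal{M}(v) = 0$ and $\|v(0)-U^\lambda(0)\|_{H^N} \leq 2C\lambda^{-3/4}$. By Proposition \ref{flows}, the solution $v^{1/\lambda}$ has its datum in $\Gl$ and decays exponentially in $L^2$. Moreover,
$$
\|v^{1/\lambda}(0)-U_0\|_{H^N} \leq \lambda^{1/2}\|v(0)-U^\lambda(0)\|_{H^N} \leq 2C\lambda^{-1/4},
$$
which is at most $\varepsilon$ for large $\lambda$.
\end{proof}

It remains to establish the two propositions.

\begin{proof}[Proof of Proposition \ref{high}]
We first correct one degree and then iterate.

STEP I: \emph{Let $n \geq 5$ and $m_n = \lfloor(n-3)/2\rfloor$. Let $u$ be an admissible flow with parameter $b$ and $\mu_k(u) = c_k$ for $k < n$. For all $N' \in \N$ and $\varepsilon' > 0$ there is an admissible flow $u' \neq u$ with parameter $b'$ such that $\mu_k(u') = c_k$ for $k \leq n$ and}
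\begin{equation}\label{step}
\|u'-u\|_{m_n,1} + \|\langle x\rangle^{m_n}(b'-b)\|_{H^{N'}} + \|u'(0)-u(0)\|_{H^{N'}} \leq \varepsilon'.
\end{equation}
Set $L = 2B(u,\cdot)$. By \eqref{limits}, $\theta_{n,R}(u) < 1/2$ for large $R$. Hence, $I-L$ is invertible on $X_n$, and its inverse has norm at most $2$ with respect to $\|\cdot\|_{n,R}$.

Take $x_j$ and $P_j$ from Proposition \ref{packets}, and fix subspaces $P'_j \subset P_j$ of dimension $\dim Y^n + 1$. For each large $R$, a dimension count gives $p_j = p_j^R \in P'_j$ with $\|p_j\|_2 = 1$ such that the field $h_j$ from \eqref{h} satisfies
\begin{equation}\label{kernel}
\mu_k(u,(I-L)^{-1}h_j) = 0, \qquad 2 \leq k \leq n.
\end{equation}
From now on, $R$ tends to infinity along a sequence for which each $p_j^R$ converges to some $p_j^\infty \in P'_j \setminus \{0\}$. The vectors $y_j = y(p_j^\infty,x_j)$ positively span $Y^n$. Let $S$ and $\delta$ be given by Lemma \ref{brouwer} for these vectors and the value $(0,\ldots,0,c_n-\mu_n(u))$.

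For $s \in S$ define $h$ by \eqref{h}, and set
$$
a = R^{-(n-2)/2}.
$$
For large $R$, Lemmas \ref{remote}$(a)$ and \ref{contraction} give a solution $\eta \in X$ of $\eta = ah + L\eta + B(\eta,\eta)$. It depends continuously on $s$ in $X_n$, and $u' = u+\eta$ is a flow with parameter $b' = b + ah(0)$.

In what follows, error terms in $X_n$ are measured in $\|\cdot\|_{n,R}$ and are uniform in $s \in S$. Since $\eta = O(a)$, we have
$$
\eta = a\eta_1 + a^2\eta_2 + O(a^3), \qquad \eta_1 = (I-L)^{-1}h, \quad \eta_2 = (I-L)^{-1}B(\eta_1,\eta_1).
$$
The identity $(I-L)^{-1} = I + (I-L)^{-1}L$ and Lemma \ref{remote}$(c)$ yield
$$
\eta_1 = h + O(R^{-2}), \qquad \eta_2 = B(h,h) + O(R^{-2}).
$$
By \eqref{kernel}, $\mu_k(u,\eta_1) = 0$. Using \eqref{mu-est} and Lemma \ref{remote}$(c)$ once more, we obtain for $2 \leq k \leq n$ that
\begin{align*}
\mu_k(u')-\mu_k(u) &= a^2\big(\mu_k(\eta_1) + 2\mu_k(u,\eta_2)\big) + O(a^3R^{k-1})\\
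&= a^2\mu_k(h) + O(a^2R^{k-3} + a^3R^{k-1}).
\end{align*}
Lemma \ref{remote}$(b)$ now shows that
$$
\Phi_R(s) := \left(\frac{\mu_k(u')-\mu_k(u)}{a^2R^{k-2}}\right)_{2 \leq k \leq n} = \sum_{j=1}^Js_j\,y(p_j^R,x_j) + O(R^{-1}+aR).
$$
As $n \geq 5$, we have $aR \leq R^{-1/2}$. Therefore, $\Phi_R(s) \to \sum_js_jy_j$ uniformly on $S$. For large $R$, Lemma \ref{brouwer} gives $s \in S$ with $\Phi_R(s) = (0,\ldots,0,c_n-\mu_n(u))$. Since $a^2R^{n-2} = 1$, this means that $\mu_k(u') = c_k$ for all $k \leq n$.

We have $h \neq 0$, whence $u' \neq u$. By \eqref{weights} and Lemma \ref{remote}$(a)$, the first two terms in \eqref{step} are $O(aR^{m_n}) = O(R^{-1/2})$. The third one is $O(a)$ by \eqref{flow} and \eqref{B-zero}. Finally, $\theta_{0,1}(u') \leq \theta_{0,1}(u) + O(a)$. Thus, $u'$ is as required for large $R$.

STEP II: \emph{Passage to the limit.} Set $u_4 = u$. For $n \geq 5$ let $u_n$, with parameter $b_n$, be obtained from $u_{n-1}$ by Step I with $N' = N+n$ and $\varepsilon' = \varepsilon_n$, where
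$$
\varepsilon_5 = \varepsilon/2, \qquad \varepsilon_n = 2^{-n}\min\{\varepsilon,\|u_5-u\|_{0,1}\}, \quad n \geq 6.
$$
Since $m_n \to \infty$, the sequence $(u_n)$ converges in $X$ to some $v$, and $(b_n)$ converges in $\D$. By the continuity of $B$ and $\mathcal{M}$, $v$ is a flow with $\mathcal{M}(v) = c$. The choice of $\varepsilon_n$ ensures that $v \neq u$ and $\|v(0)-u(0)\|_{H^N} \leq \varepsilon$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{low}]
All constants in this proof are independent of $\lambda \geq 1$. Set $z(t) = U^\lambda(t)$ for $0 \leq t \leq 1$ and $z(t) = 0$ for $t > 1$. Theorem \ref{known}$(b)$ gives
\begin{equation}\label{z-sup}
\|z(t)\|_\infty \leq C\lambda(1+\lambda^2t)^{-3/2}.
\end{equation}

STEP I: \emph{For each $M > 0$ there is a bounded continuous function $\psi \geq 1$ such that}
\begin{equation}\label{psi}
M\int_0^t(t-s)^{-1/2}\|z(s)\|_\infty\,\psi(\lambda^2s) \dd s \leq \psi(\lambda^2t), \qquad t \geq 0, \ \lambda \geq 1.
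\end{equation}
By \eqref{z-sup} and a change of variables, it suffices to arrange that
$$
CM\int_0^t(t-s)^{-1/2}(1+s)^{-3/2}\psi(s) \dd s \leq \psi(t), \qquad t \geq 0.
$$
Choose $t_0$ such that $CM\int_0^t(t-s)^{-1/2}(1+s)^{-3/2} \dd s \leq 1$ for $t \geq t_0$, and $\nu > 0$ such that $CM(\pi/\nu)^{1/2} \leq 1$. Then, $\psi(t) = \exp(\nu\min\{t,t_0\})$ has the required property.

STEP II: \emph{For each $m \in \N$ it holds that}
\begin{equation}\label{z-curl}
\sup_{t \geq 0}\|\rho_{m,1}\curl z(t)\|_1 \leq C_m\lambda^{-1}.
\end{equation}
On $[0,1]$, the field $\Omega = \curl z$ solves the linear equation
$$
\Omega(t) = e^{t\Delta}\Omega(0) + \int_0^t\curl e^{(t-s)\Delta}(z\times\Omega)(s) \dd s.
$$
Apply Step I with $M$ large, depending on $m$. The integral operator then has norm at most $1/2$ with respect to both
$$
\sup_{0 \leq t \leq 1}\frac{\|\Omega(t)\|_2}{\psi(\lambda^2t)} \qquad \mbox{and} \qquad \sup_{0 \leq t \leq 1}\frac{\|\rho_{m,1}\Omega(t)\|_1}{\psi(\lambda^2t)}.
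$$
The first norm shows that $\Omega$ is the sum of the Neumann series. The second one gives \eqref{z-curl}, because $\|\rho_{m,1}\Omega(0)\|_1 \leq \lambda^{-1}\|\rho_{m,1}\curl U_0\|_1$.

Together with \eqref{z-sup}, this shows that $z \in X$ and, for each $m \in \N$,
\begin{equation}\label{z-small}
|z(1)|_{m,1} + \int_0^1|z(t)|_{m,1} \dd t = O(\lambda^{-1}), \qquad \int_0^1\|\rho_{m,1}\ell(z,z)\|_1 \dd t = O(\lambda^{-2}).
\end{equation}

STEP III: \emph{$z$ is an approximate admissible flow.} Take $\psi$ from Step I with $M = 8C_*$, and use the gauge $\phi(t) = e^{-5t}\psi(\lambda^2t)$. The constants $A = \sup\psi$ and $\beta$ do not depend on $\lambda$. In the integral defining $\theta_{m,R}(z)$, the term $\|z(s)\|_\infty$ contributes at most $1/4$ on $s < t$, by \eqref{psi}. The remaining contributions are $O(\lambda^{-1})$, by \eqref{z-curl} and \eqref{z-small}. Hence,
\begin{equation}\label{z-theta}
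\theta_{m,R}(z) \leq 1/4 + O(\lambda^{-1}).
\end{equation}

Set $b_0 = (1-\chi(D))z(0) \in \D$. We apply Duhamel's formula to $(1-\chi(D))U^\lambda$ forwards from time $0$, and to $\chi(D)U^\lambda$ backwards from time $1$. This gives
$$
r(t) := e^{t\Delta}b_0 + B(z,z)(t) - z(t) = G(t-1)z(1), \qquad t \geq 0.
$$
By Lemma \ref{kernels} and \eqref{z-small}, $\|r\|_{m,1} = O(\lambda^{-1})$ for each $m \in \N$.

STEP IV: \emph{Correction of the moments.} Apply Proposition \ref{packets} with $n = 4$ and fix $p_j \in P_j\setminus\{0\}$. Let $S$ and $\delta$ be given by Lemma \ref{brouwer} for $y_j = y(p_j,x_j)$ and $c = 0$. By Lemma \ref{remote}$(b)$, we may fix $R \geq R_4$ such that the field $h$ from \eqref{h} satisfies
\begin{equation}\label{h-close}
\Big|(R^{2-k}\mu_k(h))_{2 \leq k \leq 4} - \sum_js_jy_j\Big| \leq \delta/2, \qquad s \in S.
\end{equation}
These choices do not depend on $\lambda$.

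Set $a = \lambda^{-3/4}$. For large $\lambda$, \eqref{z-theta} and Lemma \ref{contraction} give a solution $\eta \in X$ of
$$
\eta = ah + r + 2B(z,\eta) + B(\eta,\eta), \qquad \|\eta\|_{4,R} = O(a),
$$
which depends continuously on $s \in S$ in $X_4$. Then, $u = z+\eta$ is a flow with parameter $b_0+ah(0)$. By \eqref{z-theta}, it is admissible for large $\lambda$.

Since $g$ is integrable on $[-1,\infty)$, \eqref{B-pointwise} and \eqref{z-small} yield $\int_0^\infty|B(z,\eta)|_{4,R} \dd t = O(a\lambda^{-1})$. Consequently,
$$
\int_0^\infty|\eta-ah|_{4,R} \dd t = O(\lambda^{-1}+a\lambda^{-1}+a^2) = O(\lambda^{-1}).
$$
By the first inequality in \eqref{mu-est} and \eqref{z-small}, we get for $2 \leq k \leq 4$ that
\begin{align*}
\mu_k(u)-a^2\mu_k(h) &= \mu_k(z) + 2\mu_k(z,\eta) + \mu_k(\eta-ah,\eta+ah)\\
&= O(\lambda^{-2}+a\lambda^{-1}) = O(a^2\lambda^{-1/4}).
\end{align*}
In view of \eqref{h-close}, Lemma \ref{brouwer} applies to $\Phi(s) = (a^{-2}R^{2-k}\mu_k(u))_{2 \leq k \leq 4}$ for large $\lambda$. Hence, there is $s \in S$ such that $\mu_k(u) = 0$ for $2 \leq k \leq 4$.

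Finally,
$$
u(0)-U^\lambda(0) = ah(0) - \chi(D)U^\lambda(0) + B(u,u)(0).
$$
In $H^N$, the first term is $O(a)$ and the second one is $O(\|U^\lambda(0)\|_1) = O(\lambda^{-2})$. The third one is $O(\lambda^{-2}+a\lambda^{-1}+a^2)$ by \eqref{B-zero} and \eqref{z-small}. This completes the proof.
\end{proof}

\section{Compactly supported data}\label{sect-compact}
The unrestricted moment problem cannot be solved within the compactly supported functions. The same is true for the exponential decay problem. This follows from the classical Dirichlet quotient argument (cf.\ \cite{Ghidaglia}), applied in the self-similar variables used in \cite{GW}.

\begin{proposition}\label{compact}
Let $u_0 \in \Gl\setminus\{0\}$ and suppose that $\curl u_0$ has compact support. Then, there are $c,N > 0$ such that $\|u(t)\|_2 \geq c(1+t)^{-N}$ for all $t \geq 0$.
\end{proposition}
\begin{proof}
Let $\|\cdot\|$ denote the norm of $L^2(\R^3,e^{|y|^2/4}\dd y)$. On this space, $\mathcal{A} = -\Delta-\frac12y\cdot\nabla$ is self-adjoint and strictly positive, has compact resolvent, and satisfies $\|\mathcal{A}^{1/2}W\| = \|\nabla W\|$ \cite{EK}.

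Set $\sigma = \log(1+t)$ and $W(\sigma,y) = (\curl u)(t,(1+t)^{1/2}y)$. Regarding $u$ as a coefficient, we write the vorticity equation as $W'+\mathcal{A}W = F(\sigma)W$. By Theorem \ref{known}$(b)$,
$$
\|F(\sigma)W\| \leq (1+t)^{1/2}\|u\|_\infty\|\nabla W\| + (1+t)\|\nabla u\|_\infty\|W\| \leq Ce^{-\sigma}\|\mathcal{A}^{1/2}W\|.
$$
Since $W(0) \in D(\mathcal{A}^{1/2})$, this linear equation has a solution for which $W'$ and $\mathcal{A}W$ are locally square integrable in $\sigma$ with respect to $\|\cdot\|$. It coincides with $W$, because the linear vorticity equation has only one solution in the usual energy class.

As long as $W \neq 0$, the quotient $q = \|\mathcal{A}^{1/2}W\|^2/\|W\|^2$ satisfies
$$
\frac{q'}{2} = \frac{-\|(\mathcal{A}-q)W\|^2 + \langle FW,(\mathcal{A}-q)W\rangle}{\|W\|^2} \leq \frac{C^2}{4}e^{-2\sigma}q.
$$
Hence, $q$ is bounded, and $(\log\|W\|)' \geq -q-Cq^{1/2}$ is bounded from below. Therefore, $W$ never vanishes and $\|W(\sigma)\| \geq ce^{-N'\sigma}$ for some $c,N' > 0$.

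As $q$ is bounded, $W/\|W\|$ stays in a compact subset of the unit sphere. Thus, $\|W\|_2 \geq c'\|W\|$ for some $c' > 0$, and $\|\curl u(t)\|_2$ is bounded from below by a multiple of a power of $1+t$. The energy identity $\|u(t)\|_2^2 = 2\int_t^\infty\|\curl u(s)\|_2^2 \dd s$ gives the result.
\end{proof}

\begin{remark}
Two questions are not settled here. First, our construction gives no rate of spatial decay for $u_0$ beyond membership in $\Sw$, and we do not know which Gelfand-Shilov spaces contain data as in Theorem \ref{main}$(a)$. Second, we do not know whether the finite set $\T$ can be replaced by an interval, that is, whether a non-zero solution in $\R^3$ can avoid instantaneous spreading \cite{BM} altogether.
\end{remark}

\begin{thebibliography}{99}
\bibitem{Boas} R.~P. Boas, \emph{The Stieltjes moment problem for functions of bounded variation}, Bull. Amer. Math. Soc. \textbf{45} (1939), 399--404.
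\bibitem{B04} L. Brandolese, \emph{Space-time decay of Navier-Stokes flows invariant under discrete rotation groups}, Math. Ann. \textbf{329} (2004), 685--706.
\bibitem{B09} L. Brandolese, \emph{Concentration-diffusion effects in viscous incompressible flows}, Indiana Univ. Math. J. \textbf{58} (2009), 789--806.
\bibitem{BM} L. Brandolese, Y. Meyer, \emph{On the instantaneous spreading for the Navier-Stokes system in the whole space}, ESAIM Control Optim. Calc. Var. \textbf{8} (2002), 273--285.
\bibitem{BO} L. Brandolese, T. Okabe, \emph{Annihilation of slowly-decaying terms of Navier-Stokes flows by external forcing}, Nonlinearity \textbf{34} (2021), 1733--1757.
\bibitem{Deb} A. Debrouwere, \emph{Solution to the Stieltjes moment problem in Gelfand-Shilov spaces}, Studia Math. \textbf{254} (2020), 295--323.
\bibitem{DLS} C. De Lellis, L. Sz\'ekelyhidi Jr., \emph{Dissipative continuous Euler flows}, Invent. Math. \textbf{193} (2013), 377--407.
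\bibitem{DS} S.~Yu. Dobrokhotov, A.~I. Shafarevich, \emph{Some integral identities and remarks on the decay at infinity of the solutions to the Navier-Stokes equations in the entire space}, Russian J. Math. Phys. \textbf{2} (1994), 133--135.
\bibitem{EK} M. Escobedo, O. Kavian, \emph{Variational problems related to self-similar solutions of the heat equation}, Nonlinear Anal. \textbf{11} (1987), 1103--1133.
\bibitem{GW} Th. Gallay, C.~E. Wayne, \emph{Long-time asymptotics of the Navier-Stokes and vorticity equations on $\R^3$}, Phil. Trans. R. Soc. Lond. A \textbf{360} (2002), 2155--2188.
\bibitem{Ghidaglia} J.-M. Ghidaglia, \emph{Some backward uniqueness results}, Nonlinear Anal. \textbf{10} (1986), 777--790.
\bibitem{KNSS} G. Koch, N. Nadirashvili, G. Seregin, V. \v{S}ver\'ak, \emph{Liouville theorems for the Navier-Stokes equations and applications}, Acta Math. \textbf{203} (2009), 83--105.
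\bibitem{Leray} J. Leray, \emph{Sur le mouvement d'un liquide visqueux emplissant l'espace}, Acta Math. \textbf{63} (1934), 193--248.
\bibitem{MS} T. Miyakawa, M.~E. Schonbek, \emph{On optimal decay rates for weak solutions to the Navier-Stokes equations in $\R^n$}, Math. Bohem. \textbf{126} (2001), 443--455.
\bibitem{Polya} G. P\'olya, \emph{Sur l'ind\'etermination d'un probl\`eme voisin du probl\`eme des moments}, C. R. Acad. Sci. Paris \textbf{207} (1938), 708--711.
\bibitem{S85} M.~E. Schonbek, \emph{$L^2$ decay for weak solutions of the Navier-Stokes equations}, Arch. Rational Mech. Anal. \textbf{88} (1985), 209--222.
\bibitem{S91} M.~E. Schonbek, \emph{Lower bounds of rates of decay for solutions to the Navier-Stokes equations}, J. Amer. Math. Soc. \textbf{4} (1991), 423--449.
\bibitem{SSS} M.~E. Schonbek, T.~P. Schonbek, E. S\"uli, \emph{Large-time behaviour of solutions to the magneto-hydrodynamics equations}, Math. Ann. \textbf{304} (1996), 717--756.
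\bibitem{SW} M.~E. Schonbek, M. Wiegner, \emph{On the decay of higher-order norms of the solutions of Navier-Stokes equations}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{126} (1996), 677--685.
\bibitem{Wiegner} M. Wiegner, \emph{Decay results for weak solutions of the Navier-Stokes equations on $\R^n$}, J. London Math. Soc. (2) \textbf{35} (1987), 303--313.
\end{thebibliography}

\end{document}
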